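\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\tp}{\tilde{\partial}}
\newcommand{\lm}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Dispersive Deformations of Semi-Hamiltonian Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every analytic semi-Hamiltonian system of hydrodynamic type has, locally, nontrivial integrable dispersive deformations to all orders, which preserve all its hydrodynamic symmetries and conservation laws. If the system has a Dubrovin-Novikov Hamiltonian structure, the deformations can be chosen to have a local Hamiltonian structure as well. We also show that the Miura classes of such deformations of an $n$-component system correspond bijectively to $n$-tuples of Miura classes of deformations of the scalar Riemann-Hopf hierarchy.
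\vskip 0.3cm
\noindent{\bf Keywords}\ \ semi-Hamiltonian system; dispersive deformation; Hamiltonian structure; central invariant; reciprocal transformation
\end{abstract}

\tableofcontents

\section{Introduction}
Semi-Hamiltonian systems form the basic class of integrable systems of hydrodynamic type. Tsarev \cite{Ts} introduced them when he proved the integrability of the diagonal systems that are Hamiltonian in the sense of Dubrovin and Novikov \cite{DN}. They occur in gas dynamics, in Whitham theory and in 2D topological field theory, and many of them are long wave limits of soliton equations. Here we show that all of them are limits of integrable dispersive hierarchies, in the formal sense used in the classification program of \cite{DZ, Du08, Du10}.

A system with distinct characteristic velocities
\begin{equation}\label{sys}
u^i_t=w^i(u)u^i_x,\quad i=1,\dots,n,
\end{equation}
is semi-Hamiltonian if there are functions $H_i$ with
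\[\frac{\p_jw^i}{w^j-w^i}=\p_j\log H_i,\quad i\ne j,\qquad \p_j=\frac{\p}{\p u^j}.\]
It then has commuting flows and conservation laws of hydrodynamic type that depend on $n$ functions of one variable. It is Hamiltonian if the $H_i$ can be chosen so that the metric $\sum H_i^2(du^i)^2$ is flat. The deformation problem is to find, and to classify up to Miura transformations, the series
\begin{equation}\label{sys-def}
u^i_t=w^i(u)u^i_x+\sum_{k\ge1}\ve^kF^i_k(u,u_x,u_{xx},\dots),\quad \deg F^i_k=k+1,
\end{equation}
to which all these flows and conservation laws extend. Its Hamiltonian version is discussed in \cite{Du08, Du10, Yang}, and a non-Hamiltonian version in \cite{AL, ABLR}.

Existence to all orders is known when \eqref{sys} carries an additional structure. This covers the principal hierarchies of semisimple Frobenius manifolds \cite{DZ, BPS, Bur}, the semisimple bihamiltonian systems (Carlet, Posthuma and Shadrin \cite{CPS}), and the principal hierarchies of semisimple flat F-manifolds (Arsie, Buryak, Lorenzoni and Rossi \cite{ABLR}). Deformed hydrodynamic reductions of equations in $2+1$ dimensions are studied in \cite{FM}. Each of these classes depends on finitely many functions of one variable. By contrast, semi-Hamiltonian systems depend on $n(n-1)$ functions of two variables, and the Hamiltonian ones on $n(n-1)/2$. For a general Hamiltonian system \eqref{sys}, the best result we know is Yang's description of the integrable perturbations up to order $\ve^2$ \cite{Yang}.

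We solve the existence problem for every analytic system \eqref{sys} that is semi-Hamiltonian, in both versions (Theorem \ref{thm-exist}). The leading dispersion is governed by $n$ arbitrary nonvanishing functions $c_i(u^i)$. We also reduce the classification problem, again in both versions, to the case $n=1$ (Theorem \ref{thm-class}). In particular, the set of Miura classes of deformations is the same for all semi-Hamiltonian systems with $n$ components.

A related work is that of Li, Liu, Qu and Zhang \cite{LLQZ} on the Ablowitz-Ladik hierarchy; see \cite{QZ, LQW} for later developments. They obtain local Hamiltonian structures, in place of a nonlocal one, by changing the variables, and then compare them through their central invariants \cite{DLZ}. Our construction resembles that work in two respects. The first is that locality is obtained by a change of variables. The second concerns their table of central invariants: for suitable branches of the square roots, the forms $c_i\,d\lm^i$ of a pair $(\cP_a,\cP_b)$ do not depend on $\cP_b$. In our construction a second Hamiltonian structure is not needed, and there is a KdV hierarchy in each of the variables $24\int c_i\,d\lm^i$.

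We start from $n$ uncoupled KdV hierarchies and change all their times at once,
\begin{equation}\label{times}
\tilde t=t-K\varphi .
\end{equation}
Here $\varphi$ stands for the potentials of the conservation laws, and $K$ is a matrix of functions of two variables. The off-diagonal entries of $K$ can be chosen to produce any given dispersionless limit. Nonlocal terms then appear in the Hamiltonian structure, and in the flat case we cancel them by the choice of the diagonal entries.

Several ingredients are known. Without dispersion, \eqref{times} is the dressing method of Zakharov and Manakov \cite{ZM}, and the cancellation condition is a version of Zakharov's reduction \cite{Za}; its relation to nonlocal brackets appears in \cite{BF}. Reciprocal transformations of several times occur in \cite{SB}, and changes of the spatial variable of a dispersive hierarchy in \cite{LWZ}. Deformations generated by pairs of conservation laws are familiar in physics as bilocal or generalized $T\bar T$ deformations \cite{BBL, SZ, DHY}. Buryak and Troshkin have used a reciprocal transformation to reduce a particular two-component double ramification hierarchy to two KdV hierarchies.

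Sec.\,2 contains the definitions and two preliminary lemmas. In Sec.\,3 we attach a kernel $K$ to each semi-Hamiltonian hierarchy. Sec.\,4 defines the transformation \eqref{times}, and Sec.\,5 deals with its effect on Hamiltonian structures. The two main theorems are proved in Sec.\,6 and Sec.\,7, and Sec.\,8 lists what remains open.

\section{Semi-Hamiltonian hierarchies and their deformations}
All functions are germs of holomorphic functions at the origin, and there is no summation convention. Let $\cO$ be the ring of germs in $u^1,\dots,u^n$. Let $\cA_d$ be the space of polynomials of degree $d$ in the jet variables $u^{i,s}$ $(s\ge1,\ \deg u^{i,s}=s)$ with coefficients in $\cO$, and put $\cA=\prod_{d\ge0}\cA_d$. We omit $\ve$, since its power is determined by the degree. The total derivative is denoted by $\p$. Derivations and automorphisms of $\cA$ act by the chain rule and by Taylor's formula.

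An \emph{operator} is a series $\sum_{k\ge0}C_k\p^k$, where the $C_k$ are matrices over $\cA$. Operators are graded by $\deg\p=1$. Thus an operator is a differential operator of finite order in each degree, and it is invertible if its part of degree zero is.

\begin{defn}
A \emph{semi-Hamiltonian hierarchy} is given by invertible $H_1,\dots,H_n\in\cO$ such that the functions $\beta_{ij}=\p_jH_i/H_j$ $(i\ne j)$ satisfy
\begin{equation}\label{darboux}
\p_k\beta_{ij}=\beta_{ik}\beta_{kj},\quad i,j,k \text{ distinct}.
\end{equation}
Its \emph{symmetries} $w\in\cO^n$ and its \emph{densities} $h\in\cO$, $h(0)=0$, are defined by the following equations for $V_i=H_iw^i$ and $\Psi_i=\p_ih/H_i$:
\begin{equation}\label{linear}
\p_jV_i=\beta_{ij}V_j,\qquad \p_j\Psi_i=\beta_{ji}\Psi_j,\qquad i\ne j.
\end{equation}
The case $n=1$, $H_1=1$ is the \emph{Riemann-Hopf hierarchy}.
\end{defn}

We recall some facts from \cite{Ts}. The flows $X^0_w(u^i)=w^iu^i_x$ commute, and every semi-Hamiltonian system is one of the flows of such a hierarchy. Each density $h$ is conserved, and its flux along $X_w^0$ has the partial derivatives $\Psi_iV_i$. The restrictions of $V_i$ and $\Psi_i$ to the $i$-th coordinate axis can be prescribed arbitrarily. The metric $\sum H_i^2(du^i)^2$ is flat if and only if
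\begin{equation}\label{lame}
\p_j\beta_{ij}+\p_i\beta_{ji}+\sum_{k\ne i,j}\beta_{ik}\beta_{jk}=0,\quad i\ne j.
\end{equation}
We then call the hierarchy \emph{flat}. In this case the Dubrovin-Novikov operator $\cP^0$ of the metric maps the gradient of $h$ to the flow $X^0_{w(h)}$, where
\begin{equation}\label{wh}
H_i\,w(h)^i=\p_i\Psi_i+\sum_{k\ne i}\beta_{ik}\Psi_k .
\end{equation}

\begin{defn}\label{def-def}
A \emph{deformation} of the hierarchy consists of derivations $X_w$ of $\cA$ and elements $\rho_h\in\cA$, given for all symmetries $w$ and all densities $h$, with the following properties.
\begin{enumerate}
\item $X_w(u^i)=w^iu^i_x+\cdots$ and $\rho_h=h+\cdots$. The omitted terms have higher degree, and their coefficients are linear differential expressions in $w$ and in the gradient of $h$ respectively.
\item $X_{(1,\dots,1)}=\p$, $[X_w,X_{w'}]=0$ and $X_w(\rho_h)\in\p\cA$.
\end{enumerate}
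Two deformations are \emph{equivalent} if a Miura transformation, that is, an automorphism $u^i\mapsto u^i+(\text{terms of positive degree})$ commuting with $\p$, conjugates their flows $X_w$ for all $w$. Put $\psi_h=\delta\rho_h/\delta u\in\cA^n$. A deformation of a flat hierarchy is \emph{Hamiltonian} if there is a Hamiltonian operator $\cP=\cP^0+(\text{terms of degree}\ge2)$ such that
\begin{equation}\label{ham}
X_{w(h)}(u)=\cP\psi_h\quad\text{for all } h.
\end{equation}
\end{defn}

Let $\ell_w$ be the Fr\'echet derivative of $X_w(u)$. Taking the variational derivative of $X_w(\rho_h)$ gives
\begin{equation}\label{cosym}
X_w(\psi_h)+\ell_w^*\psi_h=0.
\end{equation}
The first two parts of the next lemma are proved by a leading monomial argument, as in \cite{LZ}.

\begin{lem}\label{lem-rigid}
\textup{(a)} An evolutionary derivation $Y$ with $Y(u^i)\in\cA_d$, $d\ge2$, that commutes with all $X^0_w$ is zero.

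\textup{(b)} If $\rho\in\cA_d$, $d\ge1$, and $X_w^0(\rho)\in\p\cA$ for all $w$, then $\rho\in\p\cA$.

\textup{(c)} For any deformation, an operator that annihilates all $\psi_h$ is zero.
\end{lem}
\begin{proof}
For each $N$ there is a finite-dimensional space of symmetries in which the values $\p_i^kw^i(u_0)$, $0\le k\le N$, can be prescribed for $u_0=0$, and hence for all $u_0$ near $0$. The same is true for the values $\p_i^{k+1}h(u_0)$.

Choose $w$ with $w(u_0)=0$ and $\p_iw^i(u_0)=\tau_i$. By \eqref{linear}, $\p_jw^i(u_0)=0$ for $j\ne i$. At $u=u_0$ we therefore have
\[X^0_w(u^i)=0,\quad X^0_w(u^i_x)=\tau_i(u^i_x)^2,\quad X_w^0(u^{i,s})=(s+1)\tau_iu^i_xu^{i,s}+\cdots\quad(s\ge2),\]
where the dots involve only derivatives of order less than $s$. Let $F=Y(u^i)$, $\kappa=1$ in case (a), and let $F=\delta\rho/\delta u^i$, $\kappa=0$ in case (b). At $u=u_0$, the commutation relation and the analogue of \eqref{cosym} both become
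\[X^0_w(F)=\kappa\tau_iu^i_xF.\]
Order the monomials in the $u^{j,s}$, $s\ge2$, lexicographically, with higher derivatives first. Suppose that $F|_{u=u_0}\ne0$, and let $f(u_x)\prod(u^{j,s})^{m_{js}}$ be its leading term. Since the $\tau_j$ are arbitrary, $f$ is homogeneous in $u^j_x$ of degree $\kappa\delta_{ij}-\sum_s(s+1)m_{js}$. As $f$ is a polynomial, all $m_{js}$ vanish and $d=\kappa$, contrary to the assumption. So $F=0$, which gives (a) and (b).

For (c), the part of lowest degree of the operator annihilates the gradients of all densities. By \eqref{linear}, $\p^k(\p_ih)$ equals $(u^i_x)^k\p_i^{k+1}h$ plus a combination of the $\p_j^lh$ with $l\le k$. So finitely many of the $\p^k(\p_ih)$ take arbitrary values wherever all $u^i_x\ne0$, and this part of the operator vanishes.
\end{proof}

By (b), the flows of a deformation determine $\rho_h$ up to a total derivative. The next lemma shows that locality is the only issue in the Hamiltonian property.

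\begin{lem}\label{lem-auto}
If a deformation of a flat hierarchy satisfies \eqref{ham} for some operator $\cP$, then it is Hamiltonian.
\end{lem}
\begin{proof}
Lemma \ref{lem-rigid}(c), applied to the undeformed hierarchy, shows that $\cP-\cP^0$ has degree at least $2$. By \eqref{cosym} and the commutativity of the flows, the operator
\[X_w(\cP)-\ell_w\cP-\cP\ell_w^*\]
annihilates all $\psi_h$, so it vanishes. Thus $\cP$ is invariant under all flows, and so is $\cP^*$. The lowest part of $\cP+\cP^*$ has degree at least $2$ and is invariant under all $X_w^0$. It therefore maps the gradient of any density to a flow that commutes with all $X^0_w$. By parts (a) and (c) it is zero, and so $\cP^*=-\cP$.

Let $P$ be the bivector of $\cP$. In terms of the Schouten bracket, $[P,\int\rho_h]=\pm X_{w(h)}$ and $[P,X_w]=0$. Hence $[[P,P],\int\rho_h]=0$. The contraction of $[P,P]$ with a covector $\psi$ is given by an operator whose coefficients are linear differential expressions in $\psi$. They vanish for all $\psi=\psi_h$, so by (c) they vanish identically. Thus $[P,P]=0$.
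\end{proof}

\section{The kernel of a semi-Hamiltonian hierarchy}
Let $\cV$ be the space of $n$-tuples of germs in one variable. A \emph{kernel} is a matrix of germs $K_{ij}(\lm,\mu)$. For a bilinear map $F\colon\cV\times\cV\to\cA$ we use the matrix notation
\[pFv=F(p,v),\quad (KFv)_i(\lm)=F\bigl(K_{i\bullet}(\lm,\cdot),v\bigr),\quad (pFK)_j(\mu)=F\bigl(p,K_{\bullet j}(\cdot,\mu)\bigr).\]

We shall need arguments that depend on the jet variables. Let $\cV_\cA$ be defined like $\cA^n$, with coefficients that are germs in $(u,\lm)$. In each degree, all maps of $p$ and $v$ used below are composed of differentiations, integrations, evaluations and multiplications by fixed germs. So they apply to functions that depend on parameters. We extend them to $\cV_\cA$ by treating the jet variables in $p$ and $v$ as parameters, which are identified with the true jet variables at the end. This extension of a linear map is $\cA$-linear, and identities that hold on $\cV$ remain true on $\cV_\cA$. Matrix products are associative, and a derivation $X$ of $\cA$ obeys the rule
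\[X\bigl(F(p,v)\bigr)=(XF)(p,v)+F(X(p),v)+F(p,X(v)).\]

Given a kernel $K$, put
\[I(p,v)=\sum_i\int_0^{u^i}p_i(\lm)v_i(\lm)\,d\lm,\quad \hat v=(1-KI)^{-1}v,\quad \hat p=p(1-IK)^{-1},\quad R=(1-KI)^{-1}K.\]
The geometric series converge on small polydiscs. We suppress the dependence of $\hat v,\hat p,R$ on $u$. Differentiation at fixed $\lm,\mu$ gives
\begin{equation}\label{rauch}
\begin{gathered}
\p_k\hat v_i(\lm)=R_{ik}(\lm,u^k)\hat v_k(u^k),\qquad \p_k\hat p_j(\mu)=\hat p_k(u^k)R_{kj}(u^k,\mu),\\
\p_kR_{ij}(\lm,\mu)=R_{ik}(\lm,u^k)R_{kj}(u^k,\mu).
\end{gathered}
\end{equation}
We call a linear map $\cV\to\cA$ \emph{$K$-local in $v$} if in each degree it is a finite combination of the $\hat v_i^{(k)}(u^i)$, where the derivatives are taken in $\lm$. Maps that are $K$-local in $p$ are defined in the same way using $\hat p$.

\begin{lem}\label{lem-data}
Let $K$ be a kernel, and let $e\in\cV$ have all $e_i(0)\ne0$. Then $H_i=\hat e_i(u^i)$ is a semi-Hamiltonian hierarchy with $\beta_{ij}=R_{ij}(u^i,u^j)$. The formulae
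\[V_i=\hat v_i(u^i),\qquad \Psi_i=\hat p_i(u^i)\]
identify its symmetries and its densities with $\cV$. The flux is $J^0=I(1-KI)^{-1}$. The linear differential expressions in $w$, or in the gradient of $h$, are exactly the $K$-local ones.
\end{lem}
\begin{proof}
Equations \eqref{darboux} and \eqref{linear} follow from \eqref{rauch}. By induction on the order of the Taylor coefficients, a solution $V$ of \eqref{linear} is determined by the restrictions of the $V_i$ to the respective axes. Since $\hat v=v+RIv$, the restriction of $\hat v_i(u^i)$ to the $i$-th axis is obtained from $v_i$ by a Volterra operator of the second kind, which is invertible. The same argument applies to $\Psi$. The formula for the flux follows from $\p_kJ^0(p,v)=\hat p_k(u^k)\hat v_k(u^k)$. The last assertion follows from
\[\p_l\bigl(\hat v_i^{(k)}(u^i)\bigr)=\delta_{il}\,\hat v_i^{(k+1)}(u^i)+(\p_\lm^kR_{il})(u^i,u^l)\,\hat v_l(u^l)\]
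and its analogue for $\hat p$.
\end{proof}

We call $(K,e)$ \emph{data} of the hierarchy. From now on flows and densities are labeled by $v,p\in\cV$, so that $X_e=\p$. Define
\begin{align}
W[K]_{ij}(\lm,\mu)&=\p_\mu K_{ij}(\lm,\mu)+\p_\lm K_{ji}(\mu,\lm)+\sum_kK_{ik}(\lm,0)K_{jk}(\mu,0),\label{W}\\
(\pi_Kp)_i(\lm)&=\p_\lm p_i(\lm)+\sum_kK_{ik}(\lm,0)p_k(0).\label{pi}
\end{align}

\begin{thm}\label{thm-kernel}
Every semi-Hamiltonian hierarchy has data $(K,e)$. For a flat hierarchy they can be chosen so that $W[K]=0$. Whenever $W[K]=0$, the hierarchy is flat and the map $h\mapsto w(h)$ is given by $\pi_K$.
\end{thm}
\begin{proof}
We take the off-diagonal entries of $K$ as unknowns and set
\[K_{ii}(\lm,\mu)=-\frac12\sum_{k\ne i}K_{ik}(\lm,0)\int_0^\mu K_{ik}(\nu,0)\,d\nu .\]
Then $K_{ii}(\lm,0)=0$ and $W[K]_{ii}=0$. For $i\ne j$ we impose the equation
\begin{equation}\label{fixed}
K_{ij}(\lm,\mu)=\bigl[\beta_{ij}-(R-K)_{ij}(\lm,\mu)\bigr]_{u^i=\lm,\ u^j=\mu,\ u^k=0\ (k\ne i,j)}.
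\end{equation}
Let $|\beta_{ij}|\le C$ near the origin, and consider holomorphic unknowns bounded by $2C$ on the bidisc of radius $r$. In the supremum norm, the diagonal entries and the series $R-K=KIK+KIKIK+\cdots$ have size and Lipschitz constant $O(r)$. For small $r$ the contraction principle therefore solves \eqref{fixed}. Now $\beta_{ij}$ and $R_{ij}(u^i,u^j)$ are two solutions of \eqref{darboux} whose $(i,j)$ entries agree on the $(u^i,u^j)$-plane. They coincide, by induction on the order of the Taylor coefficients. Since $V=H$ solves \eqref{linear}, the proof of Lemma \ref{lem-data} provides $e$.

For an arbitrary kernel, put
\begin{align*}
\hat W_{ij}(\lm,\mu)&=\p_\mu R_{ij}(\lm,\mu)+\p_\lm R_{ji}(\mu,\lm)+\sum_kR_{ik}(\lm,u^k)R_{jk}(\mu,u^k),\\
z_i(\lm)&=\p_\lm\hat p_i(\lm)+\sum_kR_{ik}(\lm,u^k)\hat p_k(u^k).
\end{align*}
At $u=0$ these reduce to $W[K]$ and $\pi_Kp$. By \eqref{rauch}, $\hat W_{ij}(u^i,u^j)$ is the left hand side of \eqref{lame}, and $z_i(u^i)$ is the right hand side of \eqref{wh}. The same formulae give
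\begin{align}
\p_l\hat W_{ij}(\lm,\mu)&=R_{il}(\lm,u^l)\hat W_{lj}(u^l,\mu)+R_{jl}(\mu,u^l)\hat W_{il}(\lm,u^l),\label{dW}\\
\p_lz_i(\lm)&=R_{il}(\lm,u^l)z_l(u^l)+\hat W_{il}(\lm,u^l)\hat p_l(u^l).\label{dz}
\end{align}
If $\hat W\ne0$, then by \eqref{dW} its Taylor terms of lowest total order in $(u,\lm,\mu)$ do not depend on $u$. So they are the lowest terms of $W[K]$. For the kernel constructed above they lie off the diagonal, and they survive the substitution $\lm=u^i$, $\mu=u^j$. Hence \eqref{lame} forces $\hat W=0$ and $W[K]=0$.

Conversely, by the same remark, $W[K]=0$ implies $\hat W=0$ and hence \eqref{lame}. Then \eqref{dz} shows that $z$ satisfies the first equation of \eqref{rauch}. Comparing the values at $u=0$, we obtain $z=\widehat{\pi_Kp}$.
\end{proof}

The map $\pi_K$ is surjective, so \eqref{ham} covers all flows of a Hamiltonian deformation.

\section{Change of the time variables}
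Consider a deformation of the hierarchy with data $(K,e)$. Its \emph{flux} $J(p,v)$ is the element of $\cA$ with zero constant term such that $\p J(p,v)=X_v(\rho_p)$. We have $J(p,e)=\rho_p$ and
\begin{equation}\label{closed}
X_vJ(p,v')=X_{v'}J(p,v),\qquad p,v,v'\in\cV,
\end{equation}
because the difference has positive degree and is annihilated by $\p$.

The part of $J$ of degree zero is $J^0$, and $J-J^0$ is $K$-local in both arguments. Indeed, for $F\in\cA_d$ with $d\ge1$, the formulae
\[F=\frac1d\sum_{i,s}s\,u^{i,s}\frac{\p F}{\p u^{i,s}},\qquad \frac{\p F}{\p u^{i,s}}=\sum_{l\ge0}(-\p)^l\frac{\p(\p F)}{\p u^{i,s+l+1}}\]
recover $F$ from $\p F$ without integration.

Let $L$ be another kernel. We have
\begin{equation}\label{factor}
1-LJ^0=\bigl(1-(K+L)I\bigr)(1-KI)^{-1},\qquad 1-J^0L=(1-IK)^{-1}\bigl(1-I(K+L)\bigr).
\end{equation}
So these maps are invertible on $\cV_\cA$, and they stay invertible when terms of positive degree are added to $J^0$. The following theorem gives a precise meaning to \eqref{times}.

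\begin{thm}\label{thm-transf}
Let $\tilde e\in\cV$ have all $\tilde e_i(0)\ne0$, and put
\begin{equation}\label{transf}
\tilde X_v=X_{(1-LJ)^{-1}v},\quad \tilde J=J(1-LJ)^{-1},\quad \tp=\tilde X_{\tilde e},\quad \tilde\rho_p=\tilde J(p,\tilde e).
\end{equation}
Then the elements $\tp^su^i$ can be taken as new jet variables. In these variables, $(\tilde X,\tilde\rho)$ is a deformation of the hierarchy with data $(K+L,\tilde e)$, and its flux is $\tilde J$. The transformation induces a bijection between the equivalence classes of deformations of the two hierarchies. Its inverse is the transformation defined by $(-L,e)$.
\end{thm}
\begin{proof}
\emph{Commutativity.} For $v,v'\in\cV$ put $y=(1-LJ)^{-1}v$ and $y'=(1-LJ)^{-1}v'$. Applying the derivation $X_y$ to the equation $y'=v'+LJy'$ gives
\[(1-LJ)X_y(y')=L(X_yJ)y'.\]
By \eqref{closed}, the right hand side is symmetric in $y$ and $y'$. Hence $X_y(y')=X_{y'}(y)$, and
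\[[\tilde X_v,\tilde X_{v'}]=X_{X_y(y')-X_{y'}(y)}=0.\]
It also follows that $\tilde X_v\tilde J(p,v')=(X_yJ)(p,y')+J(p,X_y(y'))$ is symmetric in $v,v'$. In particular, $\tilde X_v(\tilde\rho_p)=\tp\tilde J(p,v)$.

\emph{Locality.} We use the identities
\begin{align*}
(1-LJ)^{-1}&=(1-LJ^0)^{-1}+(1-LJ)^{-1}L\,(J-J^0)(1-LJ^0)^{-1},\\
\tilde J&=J^0(1-LJ^0)^{-1}+(1-J^0L)^{-1}(J-J^0)(1-LJ)^{-1}.
\end{align*}
By \eqref{factor}, composition with $(1-LJ^0)^{-1}$ turns maps that are $K$-local in $v$ into $(K+L)$-local ones. By the first identity, so does composition with $(1-LJ)^{-1}$. Thus $\tilde X_v(F)$ is $(K+L)$-local for every $F\in\cA$. In the second identity the first term is $I(1-(K+L)I)^{-1}$, and the second term is $(K+L)$-local in both arguments.

\emph{The new jet variables.} Let $\tilde H_i$ and $\tilde V_i$ be attached to $\tilde e$ and $v$ by the kernel $K+L$, and put $\gamma_i=\tilde H_i/H_i$. By \eqref{factor}, the leading term of $\tilde X_v(u^i)$ is $(\tilde V_i/H_i)u^i_x$. Induction on $s$ gives
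\[\tp^su^i=\gamma_i^su^{i,s}+(\text{terms of degree $s$ in lower derivatives})+(\text{terms of higher degree}).\]
So the $\cO$-linear substitution $u^{i,s}\mapsto\tp^su^i$ is an automorphism of $\cA$. In the new variables $\tp$ is the total derivative, and $\tilde X_v(u^i)=(\tilde V_i/\tilde H_i)\tp u^i+\cdots$. Together with Lemma \ref{lem-data}, this verifies Definition \ref{def-def}. The assertion about the inverse follows from $1+L\tilde J=(1-LJ)^{-1}$.

\emph{Equivalence classes.} A Miura transformation that carries $(X,\rho)$ to $(X',\rho')$ carries $J$ to $J'$. It therefore conjugates all the flows \eqref{transf}, including $\tp$, and so gives an equivalence of the transformed deformations.

It remains to examine a change of the densities with the flows fixed. By Lemma \ref{lem-rigid}(b), it has the form $\rho'_p=\rho_p+\p\sigma_p$, where we take $\sigma_p$ with zero constant term. Then $J'(p,v)=J(p,v)+X_v(\sigma_p)$. Define $s\in\cV_\cA$ by $s_i(\lm)=\sigma_{L_{i\bullet}(\lm,\cdot)}$. We have $(1-LJ')(1-LJ)^{-1}v=v-\tilde X_v(s)$, so that
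\begin{equation}\label{gauge}
\tilde X_v=\tilde X'_{v-\tilde X_v(s)}.
\end{equation}
Consider the automorphism $T(F)=\bigl(\exp(-\tilde X_z)F\bigr)\big|_{z=s}$, which differs from the identity by terms that raise the degree. Put $Y_v=T\tilde X_vT^{-1}$ for $v\in\cV$. The flows commute, so the chain rule gives $\tilde X_v(TF)=Y_{v-\tilde X_v(s)}(TF)$. Since $v\mapsto v-\tilde X_v(s)$ is invertible on $\cV_\cA$, comparison with \eqref{gauge} yields $\tilde X'_v=T\tilde X_vT^{-1}$. Thus the two transformed deformations are equivalent.
\end{proof}

\section{Hamiltonian structure of the transformed hierarchy}
We now show that the nonlocal terms created by \eqref{transf} are controlled by \eqref{W}.

\begin{thm}\label{thm-ham}
If $W[K]=W[K+L]=0$, then the transformation \eqref{transf} takes Hamiltonian deformations to Hamiltonian deformations.
\end{thm}
\begin{proof}
Write $\pi=\pi_K$ and $\tilde\pi=\pi_{K+L}$. By assumption and Theorem \ref{thm-kernel}, $X_{\pi q}(u)=\cP\psi_q$ for $q\in\cV$. Let $\tilde\psi_p$ be the variational derivative of $\tilde\rho_p$ in the new jet variables. By Lemma \ref{lem-auto}, it suffices to obtain $\tilde X_{\tilde\pi p}(u)$ from $\tilde\psi_p$ by an operator in $\tp$ that does not depend on $p$.

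\emph{Step 1. Green's formulae.} Let $\delta$ be the differential on $\cA$. Derivations act on one-forms by the Lie derivative, and $\iota_v$ denotes contraction with $X_v$. Integration by parts defines one-forms $\alpha_q$ and $\Gamma(q,v)$ such that
\[\delta\rho_q=\psi_q\cdot\delta u+\p\alpha_q,\qquad \psi_q\cdot\ell_v(\delta u)-\ell_v^*(\psi_q)\cdot\delta u=\p\,\Gamma(q,v).\]
The form $\Gamma(q,v)=\sum_iw^i\psi_{q,i}\,\delta u^i+\cdots$ depends on $q$ only through the $\p^k\psi_{q,i}$. Apply $X_v$ to the first equation and use \eqref{cosym}. Since $\p$ is injective on one-forms, we get
\begin{equation}\label{dJ}
\delta J(q,v)=\Gamma(q,v)+X_v\alpha_q .
\end{equation}
Put $S(q,v)=J(q,v)-\iota_v\alpha_q$. Its part of degree zero is $J^0$, and
\begin{equation}\label{dS}
\p S(q,v)=\psi_q\cdot X_v(u),\qquad X_vS(q,v')=\iota_{v'}\Gamma(q,v).
\end{equation}
The second formula follows from \eqref{closed} and \eqref{dJ}.

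As $\cP$ is skew-adjoint, $\psi_p\cdot\cP\psi_q+\psi_q\cdot\cP\psi_p=\p B(p,q)$, where $B$ is bilinear in the $\p^k\psi_p$ and the $\p^l\psi_q$. The part of $B$ of degree zero is $\sum_k\hat p_k(u^k)\hat q_k(u^k)$. Comparing constant terms, we find
\begin{equation}\label{green}
S(p,\pi q)+S(q,\pi p)=B(p,q)-\sum_kp_k(0)q_k(0).
\end{equation}

\emph{Step 2. A module of local expressions.} For $p\in\cV$ put
\[g=p(1-SL)^{-1},\qquad \phi_{i,k}=(\p^k\psi_{q,i})\big|_{q=g},\qquad y=(1-LJ)^{-1}\tilde e,\]
so that $\tp=X_y$. Let $\cN$ be the set of series $\sum c_{ik}\phi_{i,k}$ with $c_{ik}\in\cA$ independent of $p$. We count $\phi_{i,k}$ as having degree $k$. Differentiating $p=g(1-SL)$ gives
\[\tp g=g(X_yS)L(1-SL)^{-1}.\]
By \eqref{dS}, this is a combination of the $\phi_{i,k}$ whose coefficients lie in $\cV_\cA$, have positive degree and do not depend on $p$. By \eqref{cosym},
\[\tp\phi_{i,k}=-\bigl(\p^k(\ell_v^*\psi_q)_i\bigr)\big|_{q=g,\,v=y}+(\p^k\psi_{q,i})\big|_{q=\tp g}=\gamma_i\phi_{i,k+1}+\cdots\in\cN .\]
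The omitted terms have degree at least $k+1$, and those of degree $k+1$ involve only $\phi_{j,l}$ with $l\le k$. This triangular system can be solved for the $\phi_{i,k}$. Hence $\cN$ consists exactly of the results of applying operators in $\tp$ to $\phi=(\phi_{1,0},\dots,\phi_{n,0})$.

\emph{Step 3. The variational derivatives.} From $y=\tilde e+LJy$ we get $\delta y=L\,\delta(Jy)$. Therefore
\[\delta\tilde\rho_p=g(1-SL)\,\delta(Jy)=(\delta J)(g,y)+(J-S)(g,\delta y).\]
The Lie derivative of the form $\alpha_g$ along $X_y$ is
\[\tp(\alpha_g)=(X_v\alpha_q)\big|_{q=g,\,v=y}+\alpha_{\tp g}+(J-S)(g,\delta y).\]
By \eqref{dJ}, these two formulae give
\[\delta\tilde\rho_p=\Gamma(g,y)-\alpha_{\tp g}+\tp(\alpha_g).\]
The first two terms on the right have coefficients in $\cN$. We expand them in the forms $\delta(\tp^su^i)$ and integrate by parts. This shows that $\tilde\psi_{p,i}\in\cN$, with leading term $\gamma_i\phi_{i,0}$. So $\tilde\psi_p$ is obtained from $\phi$ by an invertible operator in $\tp$, and it remains to prove that $\tilde X_{\tilde\pi p}(u^i)\in\cN$.

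\emph{Step 4. Cancellation of the nonlocal terms.} Fix $i$ and $\lm$, and put $l=L_{i\bullet}(\lm,\cdot)$. By \eqref{green} and \eqref{pi},
\[\bigl((1-LS)\pi g\bigr)_i(\lm)=(\tilde\pi g)_i(\lm)+S(g,\pi l)-B(l,g).\]
Substituting $g=p+gSL$ into the first term on the right, we obtain
\begin{equation}\label{tail}
\bigl((1-LS)\pi g\bigr)_i(\lm)=(\tilde\pi p)_i(\lm)-B(l,g)+S(g,\theta),
\end{equation}
where
\[\theta_m(\nu)=(\pi l)_m(\nu)+\bigl(\tilde\pi L_{m\bullet}(\nu,\cdot)\bigr)_i(\lm)=\bigl(W[K+L]-W[K]\bigr)_{im}(\lm,\nu).\]
The last term of \eqref{tail} is the nonlocal one, since $S(q,v)=\p^{-1}(\psi_q\cdot X_v(u))$. It vanishes by assumption. Thus
\[z:=(1-LS)^{-1}\tilde\pi p=\pi g+(1-LS)^{-1}LBg .\]
We have $X_{\pi g}(u^{i,s})=\p^s(\cP\psi_q)^i|_{q=g}$, and $B(\cdot,g)$ is linear in the $\phi_{j,k}$. Hence $X_z(u^{i,s})\in\cN$ for all $s\ge0$. Finally,
\[(1-LJ)^{-1}\tilde\pi p=z+(1-LJ)^{-1}L(J-S)z,\]
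and $(J-S)(q,z)=\iota_z\alpha_q$ is linear in the $X_z(u^{j,s})$. Therefore $\tilde X_{\tilde\pi p}(u^i)\in\cN$, as required.
\end{proof}

\section{Existence of dispersive deformations}
We measure dispersion by linearizing the flows at constant solutions. Let $\mathfrak m\subset\cA$ be the ideal of elements of positive degree, and let $\mathfrak m^2$ consist of the series without terms of order $0$ or $1$ in the jet variables. Then $\mathfrak m/\mathfrak m^2$ is a free $\cO[[\xi]]$-module with basis $u^i_x$, where $\xi$ acts as $\p$. The flow $X_w$ acts on it by a matrix $\xi\,\mathrm{diag}(w^i)+O(\xi^2)$. We call its eigenvalues $\omega^i_w$ the \emph{dispersion laws}. They are invariant under Miura transformations, cf.\ \cite{AL}.

\begin{thm}\label{thm-exist}
Let $H_1,\dots,H_n$ be any semi-Hamiltonian hierarchy, and let $c_i(u^i)$ be any germs with $c_i(0)\ne0$. Then the hierarchy has a deformation that contains only even powers of $\ve$ and has the dispersion laws
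\begin{equation}\label{disp}
\omega^i_w=w^i\xi+\frac{2c_i(u^i)}{H_i^2}\,\p_iw^i\,\xi^3+O(\xi^5).
\end{equation}
If the hierarchy is flat, this deformation is Hamiltonian. These deformations are nontrivial, and different choices of the $c_i$ give inequivalent ones.
\end{thm}
\begin{proof}
Replace $u^i$ by $24\int_0^{u^i}c_i$ and $H_i$ by $H_i/(24c_i)$. This preserves the flows and the metric, and it turns \eqref{disp} into the same formula with $c_i=\frac1{24}$. So we may assume that $c_i=\frac1{24}$.

We first write the KdV hierarchy in the form of Definition \ref{def-def}. The Gelfand-Dickey polynomials \cite{GD}
\[r_0=1,\quad r_1=u,\quad r_2=u^2+\tfrac16u_{xx},\quad\dots,\quad r_m=u^m+\cdots\]
have weight $2m$ when $\p^su$ is given weight $s+2$. They satisfy $\p r_m/\p u=\delta r_m/\delta u=mr_{m-1}$, and the flows $u_t=\p r_m$ commute and conserve all $r_k$. For germs $h$ and $w$, put
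\[\rho_h=\sum_{k\ge0}\frac{h^{(k)}(u)}{k!}\,r_k\big|_{u=0},\qquad X_w(u)=\p\rho_f,\quad f=\int_0^uw .\]
Here only $u$, and not its derivatives, is set to zero. The terms of $r_k|_{u=0}$ have even degrees not less than $2k/3$, so the sum is finite in each degree. By Taylor's formula, $\rho_{u^m}=r_m$. Consequently the identities
\[[X_w,X_{\bar w}]=0,\qquad \frac{\delta}{\delta u}X_w(\rho_h)=0,\qquad X_{h''}(u)=\p\,\frac{\delta\rho_h}{\delta u}\]
hold for polynomials $w,\bar w,h$. In each degree they involve finitely many derivatives of these functions, so they hold for all germs. We thus have a Hamiltonian deformation of the Riemann-Hopf hierarchy. Its dispersion law is $w\xi+\frac1{12}w'\xi^3+O(\xi^5)$.

The direct sum of $n$ copies is a Hamiltonian deformation of the hierarchy with data $(0,\one)$, where $\one=(1,\dots,1)$. Let $(K,e)$ be the data of the given hierarchy provided by Theorem \ref{thm-kernel}, and apply Theorem \ref{thm-transf} with $L=K$ and $\tilde e=e$. The result is a deformation of the given hierarchy. In the flat case it is Hamiltonian by Theorem \ref{thm-ham}. The KdV flows have odd degrees and the fluxes have even degrees, and \eqref{transf} preserves this property.

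To find the dispersion laws, let $\zeta$ denote the action of the old total derivative on $\mathfrak m/\mathfrak m^2$. Only the part $\hat v$ of degree zero of $(1-KJ)^{-1}v$ contributes to the action of $\tilde X_v$. So $\tilde X_v$ and $\tp$ act on the $i$-th summand by
\[\omega=V_i\zeta+\tfrac1{12}\hat v_i^{(1)}(u^i)\zeta^3+O(\zeta^5),\qquad \xi=H_i\zeta+\tfrac1{12}\hat e_i^{(1)}(u^i)\zeta^3+O(\zeta^5).\]
Eliminating $\zeta$ gives
\[\omega=w^i\xi+\frac{H_i\hat v_i^{(1)}(u^i)-V_i\hat e_i^{(1)}(u^i)}{12H_i^4}\,\xi^3+O(\xi^5).\]
By \eqref{rauch}, $\hat v_i^{(1)}(u^i)=\p_iV_i-R_{ii}(u^i,u^i)V_i$, and similarly for $\hat e$. The numerator is therefore $H_i^2\p_iw^i$, which proves \eqref{disp}. The last assertion follows from the invariance of the dispersion laws.
\end{proof}

Every Hamiltonian operator with leading term $\cP^0$ can be brought to $\cP^0$ by a Miura transformation \cite{Get, DZ}. In the flat case we thus obtain commuting Hamiltonians $\int(h+O(\ve))\,dx$, one for each density $h$, with respect to the undeformed Poisson bracket.

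\begin{ex}
The equations $a_t=b_x$, $b_t=f(a)_x$ of isentropic gas dynamics are Hamiltonian, and they are diagonalizable where $f'\ne0$. Hence they have nontrivial integrable Hamiltonian deformations to all orders for every analytic $f$. Their usual regularization, the Fermi-Pasta-Ulam chain, is integrable only for exceptional $f$ \cite{Du08}.
\end{ex}

\begin{ex}
Let $n=2$, $K_{12}=K_{21}=1$, $K_{11}=K_{22}=0$ and $e=\one$, and write $a=u^1$, $b=u^2$. The transform of two KdV hierarchies can be written in closed form. Put
\[D_1=\frac{1-ab}{1+b}\,\p_x,\quad D_2=\frac{1-ab}{1+a}\,\p_x,\quad j_1=\frac{a^2}2+\frac{\ve^2}{12}D_1^2a,\quad j_2=\frac{b^2}2+\frac{\ve^2}{12}D_2^2b.\]
Then the flow with $v=(\lm,\lm)$ is
\[a_t=D_1j_1+\frac{j_2+bj_1}{1-ab}\,D_1a,\qquad b_t=D_2j_2+\frac{j_1+aj_2}{1-ab}\,D_2b.\]
\end{ex}

\section{Classification of the deformations}
By a \emph{scalar deformation} we mean a deformation of the Riemann-Hopf hierarchy. Any $n$ of them can replace the KdV hierarchies in the above construction, and this exhausts all possibilities.

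\begin{thm}\label{thm-class}
Let $(K,e)$ be the data of a semi-Hamiltonian hierarchy provided by Theorem \ref{thm-kernel}. Apply the transformation \eqref{transf} with $L=K$, $\tilde e=e$ to direct sums of $n$ scalar deformations. This gives a bijection from the $n$-tuples of equivalence classes of scalar deformations onto the equivalence classes of deformations of the hierarchy. If the hierarchy is flat, a deformation is Hamiltonian if and only if the $n$ scalar deformations are.
\end{thm}
\begin{proof}
By Theorems \ref{thm-transf} and \ref{thm-ham}, used in both directions, we may assume that $(K,e)=(0,\one)$. Write $\cV=\bigoplus_j\cV_j$ and $\one=\sum_j\one_j$ according to the components. Let $\p^{(j)}=X^0_{\one_j}$ be the part of $\p$ that acts on $u^j$ and its derivatives. Fix $i$, and put $\cV'=\bigoplus_{j\ne i}\cV_j$.

\begin{lem}\label{lem-cocycle}
Let $\eta\colon\cV'\to\cA_d$, $d\ge1$, be a finite combination of the maps $v\mapsto v_j^{(k)}(u^j)$, and assume that $X^0_v\eta(v')=X^0_{v'}\eta(v)$. Then $\eta(v)=X_v^0(\sigma)$ for some $\sigma\in\cA_{d-1}$.
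\end{lem}
\begin{proof}
Fix $j\ne i$, and regard the other components of $u$ and their derivatives as parameters. For $v\in\cV_j$ we have
\begin{equation}\label{cocycle}
\p^{(j)}\eta(v)=X^0_v\eta(\one_j).
\end{equation}
We treat separately the parts of $\eta$ of each degree $m$ in the derivatives of $u^j$. If $m\ge1$, then Lemma \ref{lem-rigid}(b) for $n=1$ gives $\eta(\one_j)=\p^{(j)}\sigma$, and \eqref{cocycle} gives $\eta(v)=X^0_v(\sigma)$. If $m=0$, the right hand side of \eqref{cocycle} contains no derivatives of $v_j$, while the left hand side does unless this part of $\eta$ is zero on $\cV_j$.

After subtracting $X^0_v(\sigma)$, we may assume that $\eta$ vanishes on $\cV_j$. Its remaining values are then annihilated by $\p^{(j)}$, so they do not involve $u^j$ or its derivatives. We repeat the argument for the other indices, each time choosing $\sigma$ independent of the components already treated.
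\end{proof}

Now take any deformation. Suppose that $U^i=u^i+\cdots$ is such that $X_v(U^i)$ has no terms of degree less than $d$ for $v\in\cV'$. For $d=2$ we may take $U^i=u^i$. Since the flows commute, the part $\eta(v)$ of degree $d$ of $X_v(U^i)$ satisfies the hypothesis of Lemma \ref{lem-cocycle}. Subtracting $\sigma$ from $U^i$ increases $d$. In the limit we obtain a Miura transformation $u^i\mapsto U^i$, after which $X_v(u^i)=0$ for all $v\in\cV_j$ and $j\ne i$.

As $X_\one=\p$, it follows that $X_{\one_j}=\p^{(j)}$. For $v\in\cV_i$, the element $X_v(u^i)$ is then annihilated by all $\p^{(j)}$ with $j\ne i$. So it involves only $u^i$ and its derivatives. Setting the other components and their derivatives to zero in $\rho_h$, for $h=h(u^i)$, gives conserved densities of these scalar flows. Thus our deformation is equivalent to a direct sum of scalar ones.

A Miura transformation between two direct sums commutes with all $\p^{(j)}$, so it is a product of scalar Miura transformations. This proves the bijection.

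A direct sum of Hamiltonian deformations is Hamiltonian. Conversely, suppose that a direct sum satisfies \eqref{ham}. Take $h=h(u^i)$, and set the other components and their derivatives to zero in the entry $\cP^{ii}$. This gives \eqref{ham} for the $i$-th summand, which is Hamiltonian by Lemma \ref{lem-auto}.
\end{proof}

\section{Conclusion}
Tsarev's condition alone guarantees the existence of integrable dispersive deformations. A Dubrovin-Novikov structure can always be preserved, and neither a second Hamiltonian structure nor a tau structure is required. Up to a change of the time variables and a Miura transformation, every deformation that preserves the conservation laws is a direct sum of scalar ones.

These results are local, they concern analytic systems, and the series \eqref{sys-def} are formal. We have not classified the scalar deformations themselves; see \cite{Du06, ALM} for that problem. Theorem \ref{thm-class} carries any such classification over to all semi-Hamiltonian hierarchies. It does not cover deformations of Burgers type, in which conservation laws are lost.

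The Ablowitz-Ladik hierarchy keeps three Dubrovin-Novikov structures of its dispersionless limit \cite{LLQZ}. It would be interesting to decide, by means of the nonlocal term in \eqref{tail}, which triples of flat metrics of a general hierarchy survive a single deformation.

\end{document}
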